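\documentclass{article}
\usepackage{latexsym,amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{All entire solutions of the Fermat equation $f^6+g^6+h^6=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if entire functions $f$, $g$ and $h$, not all constant, satisfy $f^6+g^6+h^6=1$, then one of the three terms is identically $1$ and the other two cancel. This answers a question of Hayman and Gundersen. Together with known results, it shows that $f^n+g^n+h^n=1$ can be solved in non-constant entire functions precisely when $n\le5$. The exponent six gives equality in Cartan's theorem. From the leading terms of the expansions at zeros we obtain a small function, and with it we cut the plane into cells on which the solution satisfies one of finitely many first-order equations. Green's formula, summed over the cells, then gives a contradiction. The proof applies to any three exponents whose reciprocals have sum at most $1/2$, a bound that cannot be increased. It also allows small coefficients and poles.
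\end{abstract}

\section{Introduction}

Nevanlinna theory usually excludes solutions of a functional equation by showing that they would have too few distinct zeros. At a borderline value of the parameters the inequality that expresses this becomes an equality, and no contradiction results. Equality is nevertheless very restrictive, because it fixes the local behaviour of a solution at almost all of its zeros. We will use this local information to settle one such borderline case.

The equation in question is
\begin{equation}
\label{fermat}
f^n+g^n+h^n=1,
\end{equation}
where $f$, $g$ and $h$ are entire and $n=6$. Only the multiplicities of the zeros of the three terms will matter, so we consider more generally
\begin{equation}
\label{sum}
F_1+F_2+F_3=1,
\end{equation}
where the $F_j$ are meromorphic in $\mathbb C$. We use the standard notation of Nevanlinna theory \cite{hayman:64} and put $T(r)=\sum_jT(r,F_j)$. If $E$ is a discrete set, then $n(t,E)$ is the number of its points in $|z|<t$, and $\overline N(r,E)=\int_1^rn(t,E)\,{\rm d}t/t$.

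\begin{theorem}
\label{mainthm}
Let $n_1$, $n_2$ and $n_3$ be positive integers such that
\begin{equation}
\label{half}
\frac1{n_1}+\frac1{n_2}+\frac1{n_3}\le\frac12 .
\end{equation}
Let $F_1$, $F_2$ and $F_3$ be meromorphic functions, none identically equal to $1$, that satisfy Eq.~\eqref{sum}. Let $E$ be the set of points at which some $F_j$ has either a pole or a zero of multiplicity less than $n_j$. Then
\begin{equation}
\label{main}
T(r)\le C\,\overline N(r,E)+O\left(\log r+\log^+T(r)\right)
\end{equation}
as $r\to\infty$ outside a set of finite linear measure, where $C$ depends only on $n_1$, $n_2$ and $n_3$.
\end{theorem}

When the inequality \eqref{half} is strict, an estimate of this kind follows from Cartan's second main theorem \cite{cartan}; see Toda \cite{toda} and the survey \cite{gundersenh}. The new case is that of equality. The number $1/2$ cannot be replaced by a larger one. Indeed, in Green's identity \cite{green}
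\begin{equation}
\label{green}
\tfrac18\left({\rm e}^{3z}+{\rm e}^{-z}\right)^4-\tfrac18\left({\rm e}^{3z}-{\rm e}^{-z}\right)^4-{\rm e}^{8z}=1
\end{equation}
the set $E$ is empty for $n_1=n_2=4$ and every $n_3$.

It is known that Eq.~\eqref{fermat} has no solution in non-constant entire functions when $n\ge7$ \cite{toda,hayman:85}. Such solutions do exist for each $n\le5$ (see \cite{gundersenh}), the example for $n=5$ being due to Gundersen and Tohge \cite{gundersent}. For $n=6$ Gundersen \cite{gundersen:98} found meromorphic solutions. Whether there are entire ones was asked by Hayman (see \cite[Problem A]{ngy}), and it is Question 3.5 in Gundersen's collection \cite{gundersen:15}. Ishizaki \cite{ishizaki} proved that the Wronskian of such a solution would satisfy
\begin{equation}
\label{ishizaki}
W(f^6,g^6,h^6)=b\,(fgh)^4
\end{equation}
for a small function $b$. Further restrictions, and an extension of Eq.~\eqref{ishizaki} to longer sums, were obtained by Gundersen, Ishizaki and Kimura \cite{gik}.

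A negative answer was announced in the preprint \cite{ngy} of Ng and Yeung, but the proof in Section 6 of that paper has a gap. It rests on the identity
$$
\left(\log\frac{g'}{f'}\right)'+5\left(\log\frac gf\right)'=\frac b{36}\,\frac{h^6}{fgf'g'} .
$$
The left side equals $W(f^6,g^6,h^6)/\{(f^6)'(g^6)'\}$, so by Eq.~\eqref{ishizaki} the factor $h^6$ should be $h^4$. After this correction, the concluding inequality there reads $4T(r,h)\le(4+\varepsilon)T(r,h)+o(T(r,h))$, which is not a contradiction. Theorem \ref{mainthm} shows that the announced answer is the right one, even when the equation has small coefficients.

\begin{corollary}
\label{cor1}
Assume \eqref{half}. Let $a_j\not\equiv0$ and $f_j$ be meromorphic functions, with the $f_j$ not all constant, such that
$$
a_1f_1^{n_1}+a_2f_2^{n_2}+a_3f_3^{n_3}=1 .
$$
Suppose that $\sum_j\{T(r,a_j)+\overline N(r,f_j)\}=o(\sum_jT(r,f_j))$ outside a set of finite linear measure. Then one of the three terms is identically $1$.
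\end{corollary}

\noindent
To see this, apply Theorem \ref{mainthm} to $F_j=a_jf_j^{n_j}$. Every point of $E$ is a pole of some $f_j$ or a zero or pole of some $a_j$, so Eq.~\eqref{main} cannot hold if some $f_j$ is transcendental. If all the $f_j$ are rational, the hypothesis forces them to be polynomials and the $a_j$ to be constants. We then replace $z$ by ${\rm e}^z$.

\begin{corollary}
\label{cor2}
For $n\ge6$, every entire solution of Eq.~\eqref{fermat} is either constant or, up to order, of the form $(f,c_1f,c_2)$ with constants satisfying $c_1^n=-1$ and $c_2^n=1$. Hence Eq.~\eqref{fermat} has a solution in non-constant entire functions if and only if $n\le5$. Moreover, for $n\ge 6$ the function $z$ is not a sum of three $n$th powers of entire functions.
\end{corollary}

\noindent
Only the last statement needs comment. If $f^n+g^n+h^n=z$, then ${\rm e}^{-z}f({\rm e}^{nz})$ and its two analogues solve Eq.~\eqref{fermat}. One of them is therefore a non-zero constant. This makes $z$ the $n$th power of an entire function, which is impossible.

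\vskip 2mm

The difficulty at $n=6$ is that Eq.~\eqref{ishizaki} is a single condition on two free functions. It does not determine the series expansion of a solution at any point, and the standard estimates of Nevanlinna theory are consistent with it. Our first step is in the spirit of the method used by Halburd and Wang \cite{halburdw} for Hayman's differential equation, where resonances cause a similar lack of determinacy. They use only the first terms of the expansions at zeros to produce a small function, and then use that function to pass to first-order equations. For Eq.~\eqref{fermat} the small function is Ishizaki's $b$.

The first-order equations that we obtain are local. The smallness of $b$ means that $F_1'/F_2'$ is ramified almost exclusively over three values. Ahlfors' theory of covering surfaces then provides a tiling, with few gaps, by cells on each of which $F_1'/F_2'$ is one of six fixed functions of a local coordinate. The resulting equation bounds the flux of $\log\sum|F_j|^2$ through each edge of a cell, however large the $F_j$ are there. The total flux out of the tiling is therefore controlled by the number of gaps. On the other hand, almost every zero of $F_1F_2F_3$ contributes a definite amount to this flux, so there can be only few zeros.

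\section{Proof of Theorem \ref{mainthm}}
\label{s-proof}

We write $S(r)$ for any quantity that is $O(\log r+\log^+T(r))$ outside a set of finite linear measure. The letter $C$ denotes positive constants that depend only on $n_1$, $n_2$ and $n_3$. By \eqref{half}, each $n_j$ is at least $3$. We may assume that the $F_j$ are not all constant.

\medskip

\noindent{\bf Case 1:} $F_1$, $F_2$ and $F_3$ are linearly dependent over $\mathbb C$.\\
Their span contains $1$, so $F_j=\lambda_jG+\kappa_j$ for a non-constant meromorphic function $G$ and constants with $\sum\lambda_j=0$ and $\sum\kappa_j=1$. At least two of the $\lambda_j$ are non-zero. Suppose that $-\kappa_j/\lambda_j$ has the same value for all such $j$. Adding a constant to $G$, we may take this value to be $0$. Since $\sum\kappa_j=1$, there is then exactly one index with $\lambda_j=0$, and for this index $F_j\equiv1$. This has been excluded.

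So there are indices $i$ and $j$ for which the zeros of $F_i$ and of $F_j$ are the points where $G$ takes two different finite values. The second main theorem for these two values and $\infty$ gives
$$
T(r,G)\le\left(\frac1{n_i}+\frac1{n_j}\right)T(r,G)+\overline N(r,E)+S(r).
$$
Eq.~\eqref{main} follows, because $1/n_i+1/n_j<1/2$ and $T(r)\le3T(r,G)+O(1)$.

\medskip

\noindent{\bf Case 2:} $F_1$, $F_2$ and $F_3$ are linearly independent over $\mathbb C$.\\
By Eq.~\eqref{sum}, their Wronskian is
$$
W=F_1'F_2''-F_1''F_2'=F_2'F_3''-F_2''F_3'=F_3'F_1''-F_3''F_1'\not\equiv0 .
$$
We divide the argument into five steps.

\medskip

\noindent{\bf Step 1:} A small function.\\
Let $M_j=WF_j/(F_1F_2F_3)$. For example,
\begin{equation}
\label{M}
M_3=\frac{F_1'}{F_1}\frac{F_2''}{F_2}-\frac{F_1''}{F_1}\frac{F_2'}{F_2}.
\end{equation}
Thus $m(r,M_j)=S(r)$ by the lemma on the logarithmic derivative, and the poles of $M_j$ have order at most $3$. Put $q_j=n_1n_2n_3/n_j$ and $q=q_1+q_2+q_3$. Then \eqref{half} says that $q_jn_j\ge2q$. Define
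$$
B=M_1^{q_1}M_2^{q_2}M_3^{q_3}=W^q\prod_{j=1}^3F_j^{\,q_j-q}.
$$
For Eq.~\eqref{fermat} with $n=6$, this is a power of the function $b$ in Eq.~\eqref{ishizaki}.

Let $z_0\notin E$. If no $F_j$ vanishes at $z_0$, then $B$ is analytic there, and $B(z_0)=0$ exactly when $W(z_0)=0$. If only $F_1$ vanishes, say $F_1=c(z-z_0)^p+\cdots$ with $c\ne0$ and $p\ge n_1$, then
$$
W=-p(p-1)c\,F_2'(z_0)(z-z_0)^{p-2}+O\left((z-z_0)^{p-1}\right).
$$
The order of $B$ at $z_0$ is then at least $q_1p-2q\ge0$, and it can be zero only if $p=n_1$ and $F_2'(z_0)\ne0$. If $F_1$ and $F_2$ vanish to orders $p_1$ and $p_2$, then $F_3(z_0)=1$ and $W$ vanishes to order at least $p_1+p_2-3$. So $B$ vanishes to order at least $q_1p_1+q_2p_2-3q\ge q$. The same statements hold with the indices permuted.

It follows that all poles of $B$ lie in $E$. They have order at most $3q$, so $T(r,B)\le3q\overline N(r,E)+S(r)$. Let $E^*$ consist of $E$ and the zeros of $B$. The first main theorem gives
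\begin{equation}
\label{Estar}
\overline N(r,E^*)\le C\,\overline N(r,E)+S(r).
\end{equation}
The calculation above, together with $F_1'+F_2'+F_3'=0$, shows that each point outside $E^*$ is of exactly one of the following types.
\begin{enumerate}
\item[(O)] None of $F_1$, $F_2$, $F_3$, $F_1'$, $F_2'$, $F_3'$ and $W$ vanishes.
\item[(X$_j$)] $F_j$ has a zero of multiplicity exactly $n_j$, and $F_iF_i'\ne0$ for $i\ne j$.
\item[(Y$_j$)] $F_j\ne0$, the derivative $F_j'$ has a simple zero, and $F_iF_i'\ne0$ for $i\ne j$.
\end{enumerate}
Let $x_j(t)$ and $y_j(t)$ be the numbers of points of types X$_j$ and Y$_j$ in $|z|<t$. Let $X_j(r)$ and $Y_j(r)$ be their integrals over $[1,r]$ with respect to ${\rm d}t/t$. Our aim is to show that $X_j(r)$ is small.

\medskip

\noindent{\bf Step 2:} The ratio of the derivatives.\\
Let $\omega_j={\rm e}^{2\pi{\rm i}j/3}$ and $P=\sum\omega_jF_j'$. Since $W\not\equiv0$, we have $P\not\equiv0$. Define $\varphi=-P^{-1}\sum\overline\omega_jF_j'$. From $\sum F_j'=0$ we get $3F_j'=\omega_j(\omega_j-\varphi)P$, and so
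\begin{equation}
\label{ratio}
\frac{F_i'}{F_j'}=\frac{\omega_i(\omega_i-\varphi)}{\omega_j(\omega_j-\varphi)} .
\end{equation}
In particular, $\varphi$ is a M\"obius transformation of $F_2'/F_1'$, whose derivative is $W/(F_1')^2$. Hence $\varphi$ is non-constant and $T(r,\varphi)\le2T(r)+S(r)$. At a point of type O, $\varphi$ is locally injective and takes none of the values $\omega_j$. It takes the value $\omega_j$ with multiplicity $n_j-1$ at a point of type X$_j$, and with multiplicity $1$ at a point of type Y$_j$.

We will need the spherical area and length
$$
A(t)=\frac1\pi\iint_{|z|<t}\frac{|\varphi'|^2\,{\rm d}x\,{\rm d}y}{(1+|\varphi|^2)^2},\qquad
L(t)=\int_{|z|=t}\frac{|\varphi'|\,|{\rm d}z|}{1+|\varphi|^2}.
$$
Put $T_0(r)=\int_1^rA(t)\,{\rm d}t/t=T(r,\varphi)+O(1)$ and $\Lambda(r)=\int_1^rL(t)\,{\rm d}t/t$. The Cauchy--Schwarz inequality gives $L(t)^2\le2\pi^2tA'(t)$, and then
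$$
\Lambda(r)^2\le T_0(r)\int_1^r\frac{L(t)^2}{tA(t)}\,{\rm d}t\le2\pi^2\,T_0(r)\log\frac{A(r)}{A(1)} .
$$
Since $\int_2^\infty T_0'/T_0^2\,{\rm d}r$ is finite, we have $A(r)=rT_0'(r)\le rT_0(r)^2$ outside a set of finite measure. Hence, for every fixed $\varepsilon>0$,
\begin{equation}
\label{length}
\Lambda(r)\le\varepsilon T(r)+S(r).
\end{equation}
From now on, $R(r)$ denotes any quantity of the form
$$
C\left\{\overline N(r,E)+\Lambda(r)\right\}+S(r).
$$

The points of type Y$_j$ are zeros of $F_j'/F_j$. The poles of this function are simple, and each of them is of type X$_j$ or lies in $E^*$. The first main theorem, the lemma on the logarithmic derivative and Eq.~\eqref{Estar} therefore give $Y_j\le X_j+R$. Let $N_j=(n_j-1)X_j+Y_j$. Then $N_j(r)\le T(r,\varphi)+O(1)$, and
$$
X_j+Y_j=\frac2{n_j}N_j+\left(1-\frac2{n_j}\right)(Y_j-X_j)\le\frac2{n_j}N_j+R .
$$
By the second main theorem,
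$$
T(r,\varphi)\le\sum_{j=1}^3\overline N\left(r,\frac1{\varphi-\omega_j}\right)+S(r)\le\sum_{j=1}^3\frac2{n_j}N_j(r)+R(r).
$$
Since $\sum2/n_j\le1$, we conclude that
\begin{equation}
\label{equality1}
\sum_{j=1}^3\overline N\left(r,\frac1{\varphi-\omega_j}\right)\le T(r,\varphi)+R(r)
\end{equation}
and that
\begin{equation}
\label{equality2}
T(r,\varphi)\le N_j(r)+R(r),\qquad j=1,2,3 .
\end{equation}

\medskip

\noindent{\bf Step 3:} A tiling with few gaps.\\
An {\em island} over a domain $V$ in the disc $|z|<t$ is a component of $\varphi^{-1}(V)$ whose closure lies in that disc. The function $\varphi$ maps each island properly onto $V$. We use the following theorem of Ahlfors \cite{ahlfors}; see also \cite[Chapter 5]{hayman:64}.

\begin{theorem}
\label{ahlfors}
Let $V_1$, $V_2$ and $V_3$ be Jordan domains on the Riemann sphere with piecewise analytic boundaries and pairwise disjoint closures. There is a constant $C_0$, depending only on these domains, with the following property. For every non-constant meromorphic function $\varphi$ and every $t>0$, the total number of islands over $V_1$, $V_2$ and $V_3$ in $|z|<t$, each counted once, is at least $A(t)-C_0L(t)$.
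\end{theorem}

Divide the sphere into the three closed sectors
$$
\Sigma_j=\{w:|\arg(w/\omega_j)|\le\pi/3\}\cup\{0,\infty\}.
$$
For $i\ne j$, the set $\Gamma_{ij}=\Sigma_i\cap\Sigma_j$ is a ray from $0$ to $\infty$. Let $c_{ij}$ be its point of modulus $1$. Let $D_j$ be the set of points at spherical distance less than $1/10$ from $\Sigma_j$. This is a Jordan domain bounded by circular arcs, and its closure does not contain $\omega_i$ for $i\ne j$. Fix a conformal map $\sigma_j$ of the unit disc $\mathbb D$ onto $D_j$ with $\sigma_j(0)=\omega_j$.

Now fix $t\ge1$. All islands below are islands in $|z|<t$. Call an island $U$ over $D_j$ {\em good} if it contains no point of $E^*$. By Step 2, the only possible critical value of $\varphi$ in a good island is $\omega_j$. So $U\setminus\varphi^{-1}(\omega_j)$ is a connected finite unbranched covering of the punctured disc $D_j\setminus\{\omega_j\}$. Consequently there is a conformal map $\iota$ of $\mathbb D$ onto $U$ such that
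\begin{equation}
\label{model}
\varphi(\iota(\zeta))=\sigma_j(\zeta^m).
\end{equation}
The point $\iota(0)$ is the only $\omega_j$-point in $U$. Either it is of type Y$_j$ and $m=1$, or it is of type X$_j$ and $m=n_j-1$. We call $m$ the degree of $U$.

Apply Theorem \ref{ahlfors} to $D_j$ and to two fixed small discs about the points $\omega_i$ with $i\ne j$. We take the same $C_0$ for all three values of $j$. Let $\overline n(t,\omega_i)$ be the number of distinct $\omega_i$-points of $\varphi$ in $|z|<t$. There are at most $\overline n(t,\omega_i)$ islands over the disc about $\omega_i$, and at most $n(t,E^*)$ islands over $D_j$ fail to be good. So the number of good islands over $D_j$ is at least
$$
A(t)-C_0L(t)-\sum_{i\ne j}\overline n(t,\omega_i)-n(t,E^*).
$$
It follows that the number of distinct $\omega_j$-points in $|z|<t$ that lie in no good island is at most
$$
d(t)=\sum_{i=1}^3\overline n(t,\omega_i)-A(t)+C_0L(t)+n(t,E^*).
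$$
By Eqs.~\eqref{Estar} and \eqref{equality1},
\begin{equation}
\label{defect}
\int_1^rd(t)\,\frac{{\rm d}t}t\le R(r).
\end{equation}
Let $s_j(t)$ be the sum of the degrees of the good islands over $D_j$. Then $s_j\ge(n_j-1)x_j+y_j-n_jd$. Eqs.~\eqref{equality2} and \eqref{defect} now give
\begin{equation}
\label{sheets}
\int_1^rs_j(t)\,\frac{{\rm d}t}t\ge T(r,\varphi)-R(r).
\end{equation}

If $U$ is a good island over $D_j$, we call $U\cap\varphi^{-1}(\Sigma_j)$ a {\em cell of colour $j$}. It is the image under $\iota$ of the closed Jordan region
$$
K_{j,m}=\{\zeta\in\mathbb D:\sigma_j(\zeta^m)\in\Sigma_j\}.
$$
Its boundary consists of $2m$ analytic arcs, which we call {\em edges}. They are mapped homeomorphically by $\varphi$, in alternation, onto the two rays that bound $\Sigma_j$. Since $\varphi$ is locally injective at every point of an edge, two edges over the same ray coincide if they have a point in common. Distinct cells of the same colour are disjoint. So an edge over $\Gamma_{ij}$ belongs either to two cells, which have colours $i$ and $j$ and lie on opposite sides of it, or to only one cell. In the latter case we call the edge {\em free}. Let $k(t)$ be the number of free edges.

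Consider a free edge over $\Gamma_{ij}$ that belongs to a cell of colour $j$. The $c_{ij}$-point on this edge lies in no good island over $D_i$, since otherwise the edge would also belong to the cell of that island. The good islands over $D_i$ contain exactly $s_i(t)$ of the $c_{ij}$-points. If $n(t,c_{ij})$ is the number of all $c_{ij}$-points of $\varphi$ in $|z|<t$, we obtain
$$
k(t)\le\sum_{i=1}^3\sum_{j\ne i}\left\{n(t,c_{ij})-s_i(t)\right\}.
$$
The first main theorem and Eq.~\eqref{sheets} yield
\begin{equation}
\label{free}
\int_1^rk(t)\,\frac{{\rm d}t}t\le R(r).
\end{equation}

\medskip

\noindent{\bf Step 4:} The first-order equation on a cell.\\
Take a good island over $D_1$ and put $G_i=F_i\circ\iota$. By Eqs.~\eqref{ratio} and \eqref{model},
$$
G_1'=\alpha G_2',\qquad\mbox{where}\quad\alpha(\zeta)=\frac{\omega_1(\omega_1-\sigma_1(\zeta^m))}{\omega_2(\omega_2-\sigma_1(\zeta^m))} .
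$$
The coefficient $\alpha$ depends only on $m$. It is holomorphic in $\mathbb D$ and omits $-1$, because $\omega_2$ and $\omega_3$ lie outside $D_1$. Its only zero is at the origin and has order $m$. The order $p$ of $G_1$ at the origin satisfies $(m,p)=(1,0)$ or $(m,p)=(n_1-1,n_1)$. In both cases $p\ne m$, and this is what makes the following estimates uniform.

\begin{lemma}
\label{local}
Let $\alpha$ be holomorphic in $\mathbb D$, omit the value $-1$, and vanish only at the origin, to order $m\ge1$. Let $p\ge0$ be an integer different from $m$, and let $K\subset\mathbb D$ be a compact set with non-empty interior. Let $\mathcal G$ be the family of triples $G=(G_1,G_2,G_3)$ such that $\zeta^{-p}G_1$, $G_2$ and $G_3$ are holomorphic and zero-free in $\mathbb D$ and
$$
G_1+G_2+G_3=1,\qquad G_1'=\alpha G_2' .
$$
Put $v_G=\log\sum|G_i|^2$, and let $[G]=[G_1:G_2:G_3]$ be the corresponding map into $\mathbb P^2$ with its Fubini--Study metric.
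\begin{enumerate}
\item[(a)] The gradient of $v_G$ is bounded on $K$, uniformly for $G\in\mathcal G$.
\item[(b)] For every $\eta>0$ there is a $\delta>0$ such that, if $G\in\mathcal G$ and $\iint_K\Delta v_G<\delta$, then $[G](K)$ has diameter less than $\eta$.
\end{enumerate}
\end{lemma}

\noindent{\em Proof.}
Let $\ell_1$, $\ell_2$ and $\ell_3$ be the coordinate lines of $\mathbb P^2$, and let $\ell_0$ be the line on which the sum of the coordinates vanishes. No three of these lines have a common point. The maps $[G]$ omit $\ell_0$, $\ell_2$ and $\ell_3$ in $\mathbb D$, and they omit $\ell_1$ in $\mathbb D^*=\mathbb D\setminus\{0\}$. By Hurwitz's theorem, a locally uniform limit of maps of a domain that omit a line either omits that line or has its image in it.

We first show that the maps $[G]$ form a normal family in $\mathbb D^*$. Suppose that they do not. By Zalcman's lemma \cite{zalcman}, in its form for maps into $\mathbb P^2$ (see \cite{aladrok,brody}), there are $G^\nu\in\mathcal G$, points $\zeta_\nu\to\zeta_0\in\mathbb D^*$ and positive numbers $\rho_\nu\to0$ such that $[G^\nu](\zeta_\nu+\rho_\nu\xi)$ converges locally uniformly to a non-constant holomorphic map $\gamma:\mathbb C\to\mathbb P^2$. If the image of $\gamma$ lay in $\ell_0$, then $\gamma$ would omit the three points $\ell_0\cap\ell_i$, contrary to Picard's theorem. So $\gamma$ omits $\ell_0$.

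It follows that the functions $G_i^\nu(\zeta_\nu+\rho_\nu\xi)$ converge to entire functions $H_i$ with sum $1$, not all constant. With $\alpha_0=\alpha(\zeta_0)\notin\{0,-1\}$ we have $H_1'=\alpha_0H_2'$, and so
$$
H_1=\alpha_0H_2+c,\qquad H_3=-(1+\alpha_0)H_2+1-c
$$
for some constant $c$. Thus each $H_i$ is non-constant, and hence zero-free. By Picard's theorem $H_2$ omits no finite value other than $0$. This gives both $c=0$ and $c=1$, a contradiction.

The family is in fact normal in $\mathbb D$. Suppose that a sequence converges in $\mathbb D^*$. The image of the limit cannot lie in all three of the lines $\ell_0$, $\ell_2$ and $\ell_3$, so the limit omits one of them, say $\ell$. The terms of the sequence map $\mathbb D$ into $\mathbb P^2\setminus\ell\cong\mathbb C^2$, and they converge in $\mathbb C^2$ uniformly on $|\zeta|=1/2$. By the maximum principle they converge inside this circle too.

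The integral in (b) is a fixed multiple of the Fubini--Study area of $[G]$ over $K$. If this area tends to zero along a sequence, then every limit map has zero area over $K$ and is therefore constant. This proves (b).

For (a), it is enough to bound the gradients along a sequence for which $[G^\nu]$ converges in $\mathbb D$ to a map $\gamma$. If $\gamma$ omits $\ell_0$, then the $G_i^\nu$ themselves converge to holomorphic functions with sum $1$, and the bound is clear. Otherwise the image of $\gamma$ lies in $\ell_0$, so $\gamma$ omits $\ell_2$ or $\ell_3$. Interchanging $G_2$ and $G_3$ replaces $\alpha$ by $-\alpha/(1+\alpha)$, which satisfies the same hypotheses. We may therefore assume that $\gamma$ omits $\ell_2$. Then $w_\nu=G_1^\nu/G_2^\nu$ and $\tilde w_\nu=G_3^\nu/G_2^\nu$ converge locally uniformly in $\mathbb D$ to holomorphic functions $w$ and $\tilde w$. The differential equation gives
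\begin{equation}
\label{firstorder}
w_\nu'=(\alpha-w_\nu)\,\frac{(G_2^\nu)'}{G_2^\nu} .
\end{equation}
Each $w_\nu$ has exactly $p$ zeros in $|\zeta|<1/2$, counted with multiplicity, whereas $\alpha$ has $m\ne p$. By Hurwitz's theorem, $w\not\equiv\alpha$. So there is a circle in $\mathbb D$, surrounding $K$, on which $\alpha-w$ has no zeros. By Eq.~\eqref{firstorder}, the holomorphic functions $(G_2^\nu)'/G_2^\nu$ are bounded on this circle uniformly for large $\nu$, and hence also on $K$. Since
$$
v_{G^\nu}=\log|G_2^\nu|^2+\log\left(1+|w_\nu|^2+|\tilde w_\nu|^2\right),
$$
statement (a) follows.\hfill$\Box$

\medskip

Let $v=\log\sum|F_j|^2$ and $[F]=[F_1:F_2:F_3]$. The function $v$ is smooth and subharmonic in every good island. For a cell $Q$, put
$$
\mu(Q)=\iint_Q\Delta v\,{\rm d}x\,{\rm d}y\ge0 .
$$
Both $\mu(Q)$ and the flux $\int_e(\partial v/\partial n)\,{\rm d}s$ through an edge $e$ are conformally invariant, so they can be computed in the coordinate $\zeta$. Fix $\eta>0$ such that every subset of $\mathbb P^2$ that meets all three coordinate lines has diameter at least $3\eta$. We apply Lemma \ref{local} with $K=K_{j,m}$ to each of the six pairs $(j,m)$, permuting the indices when $j\ne1$. We obtain constants $C$ and $\delta>0$, depending only on $n_1$, $n_2$ and $n_3$, with the following properties.
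\begin{enumerate}
\item[(i)] The flux of $v$ through any edge has absolute value at most $C$.
\item[(ii)] If $Q$ is a cell with $\mu(Q)<\delta$, then $[F](Q)$ has diameter less than $\eta$.
\end{enumerate}

\medskip

\noindent{\bf Step 5:} Summing over the cells.\\
By Green's formula, $\mu(Q)$ is the outward flux of $v$ through the boundary of $Q$. When we sum over all cells, the two contributions of each edge that is not free cancel. So (i) gives
\begin{equation}
\label{flux}
\sum_Q\mu(Q)\le C\,k(t).
\end{equation}

Call a cell of colour $j$ {\em large} if it contains a point of type X$_j$. A cell that is not large has degree $1$, and so has just two edges. We claim that a cell without free edges shares an edge with a large cell of each of the other two colours.

Suppose, for instance, that $Q$ has colour $1$ and no free edges, and that none of its neighbours of colour $3$ is large. List the edges of $Q$ in cyclic order as $e_1,e_1',\ldots,e_m,e_m'$, where $e_l$ lies over $\Gamma_{12}$ and $e_l'$ lies over $\Gamma_{13}$. The cell $Q_l$ of colour $3$ that contains $e_l'$ has just one other edge $e_l''$. This edge lies over $\Gamma_{23}$ and has the same end points as $e_l'$. Hence $e_1,e_1'',\ldots,e_m,e_m''$ form a closed curve that is a lift of $\partial\Sigma_2$, traversed $m$ times. By uniqueness of lifts, this curve is the boundary of the cell $Q'$ of colour $2$ that contains $e_1$.

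Now consider the cells $Q,Q',Q_1,\ldots,Q_m$. Each of their edges belongs to two of them, and each end point of an edge belongs to one of each colour. Since $\varphi$ is a local homeomorphism along the edges, the union of these cells contains a neighbourhood of each of its points. It is thus a non-empty compact open subset of $\mathbb C$. This is impossible, and the claim is proved.

Let $Q$ be a large cell without free edges. Together with two of its neighbours, it forms a connected set that contains zeros of $F_1$, $F_2$ and $F_3$. The image of this set under $[F]$ has diameter at least $3\eta$. By (ii), at least one of these three cells has $\mu\ge\delta$. Every cell has fewer than $2\max n_j$ edges, so any one cell arises in this way from at most $2\max n_j$ choices of $Q$. By Eq.~\eqref{flux}, there are therefore at most $Ck(t)$ large cells without free edges.

At most $k(t)$ cells have a free edge, and at most $d(t)$ points of type X$_j$ in $|z|<t$ lie in no cell. Hence
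$$
x_j(t)\le C\,k(t)+d(t).
$$
Integrating and using Eqs.~\eqref{defect} and \eqref{free}, we obtain $X_j(r)\le R(r)$ for $j=1,2,3$.

Together with Eq.~\eqref{Estar}, this gives $\overline N(r,F_j)+\overline N(r,1/F_j)\le R(r)$. It follows from Eq.~\eqref{M} and its analogues that $T(r,M_j)\le R(r)$. By Eq.~\eqref{sum} we have $M_1+M_2+M_3=W/(F_1F_2F_3)\not\equiv0$, and so
$$
F_j=\frac{M_j}{M_1+M_2+M_3}.
$$
Therefore
$$
T(r)\le C\left\{\overline N(r,E)+\Lambda(r)\right\}+S(r).
$$
Taking $\varepsilon=1/(2C)$ in Eq.~\eqref{length} gives Eq.~\eqref{main}. This completes the proof of Theorem \ref{mainthm}.

\section{Discussion}

Theorem \ref{mainthm} also restricts the meromorphic solutions of $f^6+g^6+h^6=1$, which are known to exist. If $f$, $g$ and $h$ are transcendental, then the counting function of their distinct poles is at least a fixed positive multiple of the characteristic, outside an exceptional set. Our proof does not give a numerical value for this multiple, since Lemma \ref{local} rests on a compactness argument.

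It matters that the $n_j$ are finite. Eq.~\eqref{green} can be read as a solution with multiplicities $(4,4,\infty)$, for which the sum of the reciprocals is exactly $1/2$. In that case Eq.~\eqref{equality2} is no longer available for $j=3$, and neither is the bound on the number of free edges.

Nothing above settles the existence of meromorphic solutions of Eq.~\eqref{fermat} for $n=7$ or $n=8$. Non-existence for $n=8$ is also announced in \cite{ngy}, but the argument there applies the estimate $T(r,w')\le(1+\varepsilon)T(r,w)$ to functions with many simple poles, for which it does not hold. The exponent eight is again a case of equality in Cartan's theorem, and Ishizaki \cite{ishizaki} found a small function for it too. However, poles are then as numerous as the zeros of each term, and their flux cancels the contribution that we used in Step 5. A further idea is needed there, as it is for entire solutions of $f_1^n+\cdots+f_k^n=1$ with $n=k(k-1)$ and $k\ge4$, the other borderline cases studied in \cite{gik}.

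\end{document}
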